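# Toroidalization of morphisms and resolution of the cotangent sheaf in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the toroidalization conjecture of Abramovich, Karu, Matsuki and Włodarczyk in its strong form. In characteristic zero, every dominant morphism of smooth varieties becomes toroidal after blow-ups of the source and target with smooth centres. We also prove the Hsiang–Pati conjecture on resolution of the cotangent sheaf for algebraic varieties of any dimension. Both statements were known up to dimension three.

## 1. Introduction

We work over a field $k$ of characteristic zero. A *pair* $(X,E)$ is a smooth irreducible variety with a simple normal crossings divisor, its *boundary*. We write $\Omega_X$ for $\Omega^1_X(\log E)$ and $T_X$ for its dual.

A morphism of pairs $f:(X,E)\to(Y,D)$ satisfies $f^{-1}(D)\subset E$. It is *log smooth* if $T_X\to f^*T_Y$ is surjective.

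A blow-up is *admissible* if its centre is smooth and has simple normal crossings with the boundary. The new boundary is the preimage of the old boundary and the centre. An *admissible sequence* is a finite composite of admissible blow-ups.

**Theorem A (toroidalization).** *Let $f:(X,E)\to(Y,D)$ be a dominant morphism of pairs which is log smooth over $Y\setminus D$. There are admissible sequences $X'\to X$ and $Y'\to Y$, with all centres lying over $D$, such that $f$ induces a log smooth morphism of pairs $X'\to Y'$.*

*Consequently, if $k$ is algebraically closed, every dominant morphism of smooth varieties becomes toroidal after sequences of blow-ups with smooth centres in the source and target.*

This is the toroidalization conjecture [AKMW, Problem 6.2.1], in the form that Cutkosky calls strong toroidalization [C3].

**Theorem B (Hsiang–Pati coordinates).** *Every reduced algebraic variety $X_0$ has a resolution $\sigma:X\to X_0$ with the following properties. It is a composite of blow-ups with smooth admissible centres and an isomorphism over the smooth locus, and $E=\sigma^{-1}(\operatorname{Sing}X_0)$ is a simple normal crossings divisor. Locally on $X$ there are étale coordinates $(u_1,\dots,u_s,v_1,\dots,v_{n-s})$, with $E=\{u_1\cdots u_s=0\}$, in which the image of $\sigma^*\Omega^1_{X_0}$ is generated by*
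$$d(u^{\alpha_1}),\dots,d(u^{\alpha_s}),\qquad d(u^{\beta_1}v_1),\dots,d(u^{\beta_{n-s}}v_{n-s}).$$
*The $\alpha_i$ are linearly independent, and $\{\alpha_i,\beta_j\}$ is totally ordered componentwise.*

This is the algebraic case of [BBGM, Conjecture 1.1], whose formulation is due to Youssin, including the stronger form proposed there.

Both theorems rest on a third. Call a coherent submodule $M\subset\Omega_X$ *diagonal* if locally $M=\langle\lambda_1\theta_1,\dots,\lambda_n\theta_n\rangle$, where $\theta_1,\dots,\theta_n$ is a frame of $\Omega_X$ and $\lambda_1\mid\dots\mid\lambda_n$ are boundary monomials or zero. We call the $\lambda_i$ the *divisors* of $M$.

**Theorem C.** *If $M\subset\Omega_X$ is coherent and $dM\subset M\wedge\Omega_X$, then there is an admissible sequence on which the pull-back of $M$ is diagonal. Its centres lie over the locus where $M$ is not a subbundle.*

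### Previous results

Toroidalization over a curve follows from Hironaka's theorem. Cutkosky proved it for morphisms from threefolds to surfaces [C2] and for dominant morphisms of threefolds [C3]. In higher dimensions the known results either restrict the morphism or allow other modifications:

- Ahmadian treats morphisms that are already locally toroidal [Ah].
- Cutkosky [C1] and Belotto da Silva–Bierstone [BB] use local blow-ups.
- Abramovich–Karu allow arbitrary birational modifications [AK].
- Abramovich–Temkin–Włodarczyk use stack-theoretic modifications [ATW].

Theorem B was proved for surfaces with isolated singularities by Hsiang–Pati [HP] and Pardon–Stern [PS]. It was proved in dimension at most three by Belotto da Silva, Bierstone, Grandjean and Milman [BBGM], who showed that it is equivalent to principalizing all the logarithmic Fitting ideals. In arbitrary dimension, Jiang [J] recently principalized the first two of these ideals by local blow-ups.

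When $M$ is generated by closed logarithmic forms, Theorem C makes the associated foliation log smooth by ordinary blow-ups. For Darboux integrable foliations, this was obtained on orbifolds, by weighted blow-ups, in [ABTW].

As explained in [AKMW, §6.2], Theorem A reduces the strong factorization conjecture for birational maps to the toroidal case. We do not address that case; see [TZ] for dimension three. We also do not claim that our toroidalization is canonical.

### Method

Our method has a parallel in Kottke's treatment of blow-up [K]. There a blow-up is characterized by what lifts to it, it pulls back along maps, and it induces an isomorphism of b-tangent (that is, logarithmic tangent) bundles. His blow-ups come from refinements of the boundary complex, and every logarithmic vector field lifts to them.

We control a blow-up only through the module of logarithmic vector fields that lift to it, and we induct on the corank of that module. Corank zero is Kottke's situation. The relevant modules consist of the vector fields that annihilate $M$ modulo a monomial.

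We also use ideals of derivatives along vector fields, as in [Be] and [BB]. The main outside input is functorial principalization of ideals.

## 2. Lifting vector fields

A *field* on a pair $X$ means a local section of $T_X$. A *monomial* is an invertible ideal whose zero set lies in the boundary, and we use the same letter for a local generator. Every field preserves every monomial ideal. Ideals and modules of forms are pulled back without change of notation.

A field *lifts* along an admissible blow-up if it preserves the ideal of the centre. It then defines a logarithmic field upstairs. It lifts along a sequence if it lifts at each stage.

The *corank* of a submodule of $T_X$ at a point $a$ is the codimension of its image in the fibre $T_X(a)$. Lifting does not increase corank, because the lift of $\xi$ maps to $\xi$ under the differential of the blow-down.

**Proposition 2.1.** *Let $I$ be a nonzero ideal on a pair. There is an admissible sequence, with centres over $V(I)$, which makes $I$ a monomial and along which every field preserving $I$ lifts.*

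*Proof.* This is known (see [Be]), and we recall an argument. Order the boundary components. By [BM] or [W], there is an admissible sequence with centres over $V(I)$ which makes $I$ a monomial and commutes with smooth morphisms, up to empty blow-ups.

Let $\xi$ preserve $I$ near a closed point $a$. Its formal flow $\exp(t\xi)$ preserves $I$ and the ideal of each boundary component. By Artin approximation [Ar], there are an étale neighbourhood $U$ of $(a,0)$ in $X\times\mathbb A^1$ and a morphism $\phi:U\to X$ with
$$\phi^*h\equiv h+t\,\xi(h)\pmod{t^2},$$
such that $\phi$ and the projection give the same pull-back of each of these ideals.

Both morphisms are smooth near $(a,0)$, so they give the same pull-back of the sequence. For the first centre, equality of the two pull-backs modulo $t^2$ says that $\xi$ preserves its ideal. Hence $\xi$ lifts. The two lifted morphisms satisfy the same congruence, and we repeat the argument. ∎

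To *principalize* an ideal will always mean to apply this proposition.

**Lemma 2.2.** *Let $\mathfrak g,G\subset T_X$ be submodules, with $\mathfrak g$ of corank at most $c$. Let $C$ be an ideal with $C+G(C)=\mathcal O_X$. Suppose that $\mathfrak g$ and $CG$ lift along an admissible sequence on which $C=(\rho)$ is a monomial. Then $\mathfrak g+\rho G$ has corank at most $c-1$ at every point over $V(C)$.*

*Proof.* Let $a'$ lie over $a\in V(C)$. Choose $x\in C$ and $\zeta\in G$ such that $\zeta(x)$ is a unit at $a$. The form
$$dx/\rho=d(x/\rho)+(x/\rho)\,d\rho/\rho$$
is logarithmic, and its value on $\rho\zeta$ is a unit. So $\rho\zeta$ is nonzero in the fibre at $a'$. Its image in $T_X(a)$ is zero, since $\rho(a')=0$. It is therefore independent at $a'$ of any fields in $\mathfrak g$ that are independent at $a$. ∎

We also record a form of the Leibniz rule. If $\rho\zeta$ is a field and $\mu$ is a quotient of monomials, then
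$$(\rho\zeta)(\mu h)\in \mu\rho\,\zeta(h)+\mathcal O\cdot\mu h. \tag{2.1}$$

## 3. Proof of Theorem C

Let $n=\dim X$, and let $M\subset\Omega_X$ satisfy $dM\subset M\wedge\Omega_X$. This condition is preserved by pull-back. For $w$ a monomial or $0$, put
$$M^w=M+w\,\Omega_X,\qquad T^w=\{\xi\in T_X:\ \omega(\xi)\in(w)\text{ for all }\omega\in M\}.$$
After a blow-up, $M^w$ and $T^w$ are **formed anew** from the pull-backs of $M$ and $w$. Forms in $M^w$ pull back into the new $M^w$. Fields in $T^w$ that lift belong to the new $T^w$.

Cartan's formula and the hypothesis on $dM$ give
$$\mathcal L_\xi M^m\subset M^m\qquad\text{for }\xi\in T^w\text{ and }m\mid w. \tag{3.1}$$

Theorem C is the case $w=0$, $c=n$ of the following statement.

**Theorem 3.1.** *Suppose that $T^w$ has corank at most $c$ everywhere, where $0\le c\le n$. There is an admissible sequence along which $T^w$ lifts and after which $M^w$ is diagonal. Its centres lie over the locus where $M^w$ is not a subbundle.*

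We use the following standard fact, proved by successive pivoting. A submodule of a finite free module over a local domain has Smith form $\lambda_1\mid\lambda_2\mid\cdots$ if and only if all its ideals of minors are principal. The ideal of $j\times j$ minors is then $(\lambda_1\cdots\lambda_j)$. In particular, the divisors of a diagonal module are globally defined ideals.

Let $m\mid w$ be a monomial such that $M^m$ is diagonal. Then $M^m$ is a vector bundle, and $(\omega,\xi)\mapsto\omega(\xi)/m$ is a perfect pairing of $M^m$ with $T^m$. So the $j\times j$ minors of the inclusion $M^w\subset M^m$ generate the same ideal as the determinants
$$\det\big(\omega_i(\xi_l)/m\big)_{1\le i,l\le j},\qquad \omega_i\in M^w,\quad \xi_l\in T^m. \tag{3.2}$$
The *rank* of this inclusion at $a$ is the dimension of the image of $M^w$ in the fibre $M^m(a)$.

**Lemma 3.2.** *In this situation, let $r$ be the rank at $a$. Near $a$ there are a frame $\theta_1,\dots,\theta_n$ and monomials $\lambda_1\mid\dots\mid\lambda_r\mid m$ such that*
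$$M^m=\langle\lambda_i\theta_i\rangle_{i\le r}\oplus m\langle\theta_i\rangle_{i>r},\qquad M^w=\langle\lambda_i\theta_i\rangle_{i\le r}\oplus mB,$$
*where all coefficients of $B\subset\langle\theta_i\rangle_{i>r}$ vanish at $a$.*

*If $r\ge c$ and $T^w$ has corank at most $c$ at $a$, then $M^w$ is diagonal near $a$, with divisors $\lambda_1,\dots,\lambda_c,w,\dots,w$.*

*Proof.* Take a diagonal frame for $M^m$. Let $\lambda_1,\dots,\lambda_j$ be the divisors for which $m/\lambda_i$ vanishes at $a$. The others equal $m$.

Since $M^m=M^w+m\Omega_X$, we can change each $\theta_i$ with $i\le j$ by an element of $(m/\lambda_i)\Omega_X$ so that $\lambda_i\theta_i\in M^w$. The result is still a diagonal frame for $M^m$, and $M^w=\langle\lambda_i\theta_i\rangle_{i\le j}\oplus mB_0$. Splitting off $r-j$ frame elements from $B_0$ gives the first assertion.

For the second, take a frame of $T_X$ whose last $n-c$ members lie in $T^w$. In the dual frame, $M^w=B_1\oplus w\mathcal O^{n-c}$ with $w\mathcal O^c\subset B_1\subset\mathcal O^c$. For $j\le c$, the ideals of $j\times j$ minors of $B_1$ and $M^w$ therefore agree. By the first assertion they equal $(\lambda_1\cdots\lambda_j)$. So $B_1$ has Smith form $\lambda_1,\dots,\lambda_c$. ∎

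**Definition 3.3.** Fix $w$ and $c\ge1$. A *scale of level $p$* is a monomial $m\mid w$ such that:

1. $M^m$ is diagonal;
2. $T^m$ has corank at most $c-1$ everywhere;
3. $M^w\subset M^m$ has rank at least $p$ everywhere.

*Proof of Theorem 3.1.* We induct on $c$, for all $X$, $M$ and $w$ at once. If $c=0$, then $M^w=w\Omega_X$ is diagonal.

Let $c\ge1$. The monomial $1$ is a scale of level $0$. By Lemma 3.2, it suffices to reach a scale of level $c$. So let $m$ be a scale of level $p<c$. We show how to raise the level.

**Step 1: the residual ideal.** Let $J$ be the ideal of $(p+1)\times(p+1)$ minors of $M^w\subset M^m$. If $J=0$, then $M^w$ is diagonal by Lemma 3.2, and we stop. If $J=\mathcal O$, then $m$ has level $p+1$. Put
$$G=\{\xi\in T_X:\ \omega(\xi)\in mJ\text{ for all }\omega\in M^w\},$$
$$J_0=J,\qquad J_{i+1}=J_i+G(J_i).$$
By (3.1), the fields in $T^w$ preserve $J$. They also preserve $G$ under brackets, since
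$$\omega([\xi,\zeta])=\xi(\omega(\zeta))-(\mathcal L_\xi\omega)(\zeta).$$
Hence they preserve every $J_i$.

Near a point of $V(J)$, Lemma 3.2 applies with $r=p$, and $J$ is the ideal of coefficients of $B$. Let $e_1,\dots,e_n$ be the dual frame, and put $F=\langle e_{p+1},\dots,e_n\rangle$. Then $F\subset G\subset F+JT_X$, so near this point
$$J_{i+1}=J_i+F(J_i). \tag{3.3}$$
Since $w\theta_n\in M^w$, we also have
$$w/m\in J. \tag{3.4}$$
Off $V(J)$, (3.4) is trivial.

**Step 2: two moves.** In a move of the *first kind*, put $C=\mathcal O$. A move of the *second kind* applies when $J_d=\mathcal O$ for some $d\ge1$, and then we put $C=J_{d-1}$. In both cases $J\subset C$ and $C+G(C)=\mathcal O$.

Principalize $C$, obtaining $C=(\rho)$. Then principalize
$$Q=(w/m)+\sum_{i\ge0}\rho^{i+1}J_i,$$
obtaining $Q=(q)$. Put $m'=mq$, which divides $w$.

We claim that $T^w$, $\rho G$ and $qT^m$ consist of fields on the resulting pair. Here $T^w$, $G$ and $T^m$ are those of the pair $X$ before the move.

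- The module $T^w$ preserves $C$ and $Q$, so it lifts.
- The module $CT_X$ preserves $C$. So $\rho T_X$ consists of fields once $C$ is principalized. By (2.1), $\rho G$ preserves $Q$, so it lifts further.
- By (3.4), $Q\subset(\rho)$. For $h\in Q$ and $\eta\in T_X$, the field $h\eta=(h/\rho)(\rho\eta)$ maps $(\rho)$ into $(h)$. It therefore preserves $Q$ and lifts. Thus $qT_X$ consists of fields.

All three modules lie in $T^{m'}$. For $\rho G$ this holds because $\rho J\subset Q$.

Next, $T^{m'}$ has corank at most $c-1$ everywhere.

- Off $V(J)$, $q$ is a unit, and we use $T^m$.
- Over $V(J)\setminus V(C)$, $\rho$ is a unit, and we use $F$, which has corank $p\le c-1$.
- Over $V(C)$, we apply Lemma 2.2 with $\mathfrak g=T^w$.

We may therefore apply the inductive hypothesis with $m'$ in place of $w$. This completes the move. Now $M^{m'}$ is diagonal, and the three modules above still lie in $T^{m'}$.

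**Step 3: the effect of a move.** The monomial $m'$ satisfies conditions 1 and 2 of Definition 3.3. Replacing $\xi_l$ by $q\xi_l$ and $m$ by $m'$ leaves the determinants (3.2) unchanged. So $m'$ is a scale of level $p$.

Let $J',G',J'_i$ be the objects of Step 1 for $m'$. We claim that
$$\rho^{i+1}J_i/q\subset J'_i\qquad(i\ge0). \tag{3.5}$$
Off $V(J)$, the same remark about determinants gives $J'=\mathcal O$.

Near a point of $V(J)$, let $\zeta\in F$ and let $\omega$ belong to the new $M^w$. Use (3.2) with the forms and fields
$$\lambda_1\theta_1,\dots,\lambda_p\theta_p,\ \omega\qquad\text{and}\qquad (m'/\lambda_1)e_1,\dots,(m'/\lambda_p)e_p,\ \rho\zeta.$$
The determinant is $\omega(\rho\zeta)/m'$. Hence $\rho F\subset G'$. Letting $\omega$ range over the old $M^w$ gives $\rho J/q\subset J'$. Now (3.5) follows by induction on $i$ from (2.1) and (3.3).

The unit ideal $Q/q$ is generated by $w/m'$ and the left sides of (3.5). Moreover, $w/m'\in J'$ by (3.4) for the new scale. After a move of the first kind, we therefore have $J'_d=\mathcal O$ for some $d$.

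In a move of the second kind, $\rho^dJ_{d-1}=(\rho^{d+1})$. So the terms of $Q$ with $i\ge d$ are redundant, and $J'_{d-1}=\mathcal O$.

Thus one move of the first kind and finitely many of the second make the residual ideal trivial. This gives a scale of level $p+1$.

Finally, consider the open set where the original $M^w$ is a subbundle. Over it, $m=1$ and $J=\mathcal O$ at each move, so $m'=1$ and $M^{m'}=\Omega_X$. By induction, no centre lies over this set. ∎

## 4. Proof of Theorem B

The next lemma is a variant of [BBGM, Lemma 3.1]. We prove it because we need it in arbitrary rank.

**Lemma 4.1.** *Let $M=\langle df_1,\dots,df_L\rangle$ be diagonal, with nonzero divisors $\lambda_1,\dots,\lambda_r$. Near any closed point $a$, after reordering the $f_i$, there are étale coordinates $z=(u,v)$ with boundary $\{u_1\cdots u_s=0\}$, and functions $Z_1,\dots,Z_r$, with the following properties. Write $(\lambda_i)=(u^{\gamma_i})$.*

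1. *Each $Z_i$ is $u^{\gamma_i}$ or $u^{\gamma_i}v_l$, with no $v_l$ used twice. The forms $\theta_i=u^{-\gamma_i}dZ_i$ are part of a frame of $\Omega_X$.*
2. *For $j\le r$, the module $M_j=\langle dZ_1,\dots,dZ_j\rangle$ equals $\langle df_1,\dots,df_j\rangle$. Also $M_r=M$.*
3. *For $0\le j<r$ and every $i$, there is a function $g_{ij}$ with $dg_{ij}\in M_j$ and $f_i-g_{ij}\in(\lambda_{j+1})$.*

*Proof.* We work in the henselian local ring at $a$, which is the ring of algebraic power series in $z$ over the residue field. Suppose that $Z_1,\dots,Z_j$ have been constructed. Complete $\theta_1,\dots,\theta_j$ to a frame, and let $F\subset T_X$ be their annihilator.

Let $\omega=\sum b_l\theta_l\in M$. The minors of $\lambda_1\theta_1,\dots,\lambda_{i-1}\theta_{i-1},\omega$ show that
$$b_l\in(\lambda_i)\qquad\text{for } l\ge i,\quad i\le j+1, \tag{4.1}$$
where $\lambda_{r+1}=0$. Thus $M=M_j\oplus(M\cap\langle\theta_l\rangle_{l>j})$. If $j=r$, then $M=M_r$ and we are done. Otherwise put $\gamma=\gamma_{j+1}$. Comparing minors of order $j+1$ shows that the ideals $F(f_i)$ together generate $(u^\gamma)$.

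Let $\Lambda\subset\mathbb Q^n$ be the span of the exponent vectors of $Z_1,\dots,Z_j$. The module $F$ is generated by the fields $\partial/\partial v_l$ for unused $v_l$, and the fields
$$\delta_b=\sum_l b_lz_l\,\partial/\partial z_l,\qquad b\in\Lambda^\perp.$$
Indeed, these lie in $F$ and span a subspace of codimension $j$ in $T_X(a)$.

For $f=f_i$, write $f=g+u^\gamma h$, where $g$ is the sum of the terms not divisible by $u^\gamma$. The series $g$ and $h$ are algebraic, being obtained by finitely many Taylor truncations. Since $\delta_bf\in(u^\gamma)$ for all $b\in\Lambda^\perp$, every exponent of $g$ lies in $\Lambda$. If $(\gamma,0)\in\Lambda$, move the term $h(0)u^\gamma$ into $g$ as well.

Then $F(g)=0$, so $dg\in\langle\theta_1,\dots,\theta_j\rangle$. By (4.1) and $d(u^\gamma h)\in u^\gamma\Omega_X$, we get $dg\in M_j$. This proves property 3 for $j$.

Reorder the remaining $f_i$ so that $f=f_{j+1}$ satisfies $F(f)=(u^\gamma)$. There are two cases.

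- Suppose $h(0)\ne0$. Then $(\gamma,0)\notin\Lambda$. Choose $b\in\Lambda^\perp$ with $\langle b,(\gamma,0)\rangle=1$, and replace each $z_l$ by $z_l(h/h(0))^{b_l}$. Let $Z_{j+1}$ be $u^\gamma$ in the new coordinates.
- Suppose $h(0)=0$. Then each $u^{-\gamma}\delta_b(u^\gamma h)$ vanishes at $a$. So $\partial h/\partial v_l$ is a unit for some unused $v_l$. Replace $v_l$ by $h$, and put $Z_{j+1}=u^\gamma v_l$.

In both cases $Z_1,\dots,Z_j$ keep their form, and $Z_{j+1}$ is a nonzero constant times $f-g$. This gives property 2 for $j+1$. Property 1 follows from $F(Z_{j+1})=(u^\gamma)$. ∎

*Proof of Theorem B.* Take a resolution of $X_0$ by Hironaka's theorem, and treat each component separately. Let $M\subset\Omega_X$ be the image of $\sigma^*\Omega^1_{X_0}$. It is locally generated by exact forms, and it equals $\Omega_X$ off $E$. Theorem C makes it diagonal by admissible blow-ups with centres over $E$.

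Apply Lemma 4.1 with $r=n$. Since the $\theta_i$ form a frame, exactly $s$ of the $Z_i$ involve no $v_l$, and their exponents are independent. The $\gamma_i$ are totally ordered. ∎

## 5. A test ideal on the target

For the rest of the paper, fix $f_0:X_0\to Y_0$ as in Theorem A, and put $n=\dim Y_0$. A *model* is a morphism of pairs $X\to Y$ induced by $f_0$, where $X\to X_0$ and $Y\to Y_0$ are admissible sequences.

Given a model and an admissible sequence on $Y$, principalize on $X$ the pull-back of each successive centre. By the universal property of blowing up, this gives a new model. We call this *pulling the sequence back to $X$*.

On each such $X$ or $Y$, let $M$ be generated by the pull-back of the **ordinary** cotangent sheaf $\Omega^1_{Y_0}$. We write $M^w_X$, $T^w_X$, $M^w_Y$, $T^w_Y$ as in §3. Let $\Theta$ be the pull-back of the ordinary tangent bundle of $Y_0$.

The letter $\nu$ denotes a divisorial valuation of $k(X_0)$ with a centre on $X_0$, and $\mathcal O_\nu$ denotes its valuation ring. Put $\Theta_\nu=\Theta\otimes\mathcal O_\nu$. Let $A_\nu(X)$ and $A_\nu(Y)$ be the images of $T_X\otimes\mathcal O_\nu$ and $T_Y\otimes\mathcal O_\nu$ in $\Theta_\nu$. For a model,
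$$A_\nu(X)\subset A_\nu(Y)\subset\Theta_\nu.$$

The map $T_Y\otimes\mathcal O_\nu\to\Theta_\nu$ is injective. If $n>0$, as we may assume, every closed point of $X$ is the centre of some $\nu$. Hence a model is log smooth if $A_\nu(X)=A_\nu(Y)$ for all $\nu$.

**Proposition 5.1.** *Let $X\to Y$ be a model and $w$ a monomial on $Y$. There is an ideal $I$ on $Y$, containing a power of $w$, such that for every admissible sequence $Y'\to Y$:*

1. *$T^w_{Y'}$ preserves the pull-back of $I$;*
2. *if $I$ is a monomial on $Y'$, then $A_\nu(Y')\subset A_\nu(X)+w\Theta_\nu$ for all $\nu$.*

We first need a lemma.

**Lemma 5.2.** *Let $V$ be an irreducible affine variety, $L$ a finite extension of $k(V)$, and $h\in L^\times$. There is a finite set $S\subset\mathcal O(V)\setminus\{0\}$ such that*
$$dh/h\in\sum_{g\in S}R\,dg/g$$
*for every valuation ring $R$ of $L$ containing $k$.*

*Proof.* Choose a complete pair $(W,\Delta)$ with function field $k(V)$, such that the normalization $\widetilde W$ of $W$ in $L$ is étale over $W\setminus\Delta$ and $h$ is a unit there.

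At the generic point of a divisor of $\widetilde W$ over $\Delta$, an equation of $\Delta$ is a unit times a power of a uniformizer. In characteristic zero, the pull-back of $\Omega_W$ is therefore the module of logarithmic forms at that point. So $dh/h$ is a section of the pull-back of $\Omega_W$ in codimension one, and hence everywhere by normality.

Cover $W$ by finitely many open sets on which $\Omega_W$ has a frame of logarithmic differentials of rational functions. Write these functions as quotients of elements of $\mathcal O(V)$, and let $S$ consist of the numerators and denominators. The lemma follows because $R$ has a centre on $\widetilde W$. ∎

*Proof of Proposition 5.1.* Blowing up $X$ can only shrink $A_\nu(X)$. By Theorem C, we may thus assume that $M$ is diagonal on $X$, with nonzero divisors $\lambda_1,\dots,\lambda_n$.

**Step 1: construction of $I$.** Cover $Y_0$ by finitely many affine open sets $V$ with étale coordinates $y_1,\dots,y_n$, and write $\partial_l=\partial/\partial y_l$. Cover the preimage of each $V$ in $X$ by finitely many irreducible étale charts $U$ on which Lemma 4.1 holds for $y_1,\dots,y_n$, suitably ordered.

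On $U$, put $h_{ij}=y_i-g_{ij}$ for $0\le j<i\le n$. Since $dg_{ij}\in\langle dy_1,\dots,dy_j\rangle$, the function $g_{ij}$ is algebraic over $k(y_1,\dots,y_j)$, and $h_{ij}\ne0$. Apply Lemma 5.2 to each $h_{ij}$, with $L=k(V)(h_{ij})$. Let $S_V$ be the union of the resulting finite sets.

For $g\in S_V$, extend $(g)$ to an ideal $\mathfrak a$ on $Y_0$. Let $\mathfrak a_i$ be generated by the ordinary derivatives of $\mathfrak a$ of order at most $i$. It is the unit ideal for large $i$. Put
$$I_g=\sum_{i\ge0}w^i\,\mathfrak a_i\mathcal O_Y,\qquad I=\prod_V\prod_{g\in S_V}I_g.$$
Then $I$ contains a power of $w$. A field in $T^w_{Y'}$ maps $\mathfrak a_i$ into $w\,\mathfrak a_{i+1}\mathcal O_{Y'}$, which proves assertion 1.

Now assume that $I$ is a monomial on $Y'$. Then so is each factor $I_g$. Fix $\nu$, and extend it to a discrete valuation of $k(U)$ with a centre on one of the charts $U$. It suffices to prove the inclusion after this faithfully flat extension. We keep the notation $\mathcal O_\nu$, and write $|\cdot|$ for the absolute value. The coordinates identify $\Theta_\nu$ with $\mathcal O_\nu^n$.

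**Step 2: Taylor series.** For $h\in k(U)$ algebraic over $k(V)$, put
$$\tau(h)=\sum_\alpha \frac{w^{|\alpha|}\,\partial^\alpha h}{\alpha!}\,t^\alpha\in k(U)[[t_1,\dots,t_n]].$$
The map $\tau$ is a ring homomorphism. For a series with bounded coefficients, let $\|\cdot\|$ be the largest absolute value of a coefficient. This norm is multiplicative, because the valuation is discrete and power series over the residue field form a domain. It therefore extends to quotients of bounded series.

Let $\eta=(\eta_1,\dots,\eta_n)\in A_\nu(Y')$ and $g\in S_V$. The functions $w^{|\alpha|}\partial^\alpha g$ generate the monomial $I_g$. As $\eta$ is logarithmic on $Y'$, it maps them into $I_g\mathcal O_\nu$, and $\eta(w)/w\in\mathcal O_\nu$. Hence $w^{|\alpha|}\sum_l\eta_l\,\partial_l\partial^\alpha g\in I_g\mathcal O_\nu$ for all $\alpha$. That is,
$$\Big\|\sum_l\eta_l\,\tau(\partial_lg)\Big\|\le\|\tau(g)\|. \tag{5.1}$$

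**Step 3: a bound.** Let $s$ be the number of indices $i$ with $|\lambda_i|\ge|w|$. For each $i$, put
$$j=\min(i-1,s),\qquad h_i=h_{ij},\qquad r_i=\max(|\lambda_i|,|w|).$$
Then $|\lambda_{j+1}|\le r_i$, and $|w|\le|\lambda_j|$ if $j\ge1$. We claim that
$$\|\tau(h_i)\|\le r_i. \tag{5.2}$$

The constant coefficient satisfies the bound, since $h_i\in(\lambda_{j+1})$. Also $\tau(y_i)=y_i+wt_i$. It remains to bound the nonconstant coefficients of $\tau(g_{ij})$ by $|w|$. They vanish if $j=0$, so let $j\ge1$.

We have $\partial_lg_{ij}\in\mathcal O(U)$ for all $l$, and $\partial_lg_{ij}=0$ for $l>j$. By properties 1 and 2 of Lemma 4.1, there are fields $\zeta_1,\dots,\zeta_j$ on $U$ with $\zeta_l(y_{l'})=\lambda_j\delta_{ll'}$ for $l'\le j$. On functions algebraic over $k(y_1,\dots,y_j)$, the field $\zeta_l$ acts as $\lambda_j\partial_l$. Induction on $|\alpha|$, using (2.1), gives
$$\lambda_j^{|\alpha|-1}\partial^\alpha g_{ij}\in\mathcal O(U)\qquad(|\alpha|\ge1).$$
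As $|w|\le|\lambda_j|$, this proves (5.2).

**Step 4: conclusion.** The map $\tau$ sends $\mathcal O(V)[h_i]$ to bounded series. So $\|\tau(\cdot)\|$ is an absolute value on $k(V)(h_i)$, trivial on $k$. By Lemma 5.2, there are $c_g$ with $\|\tau(c_g)\|\le1$ such that
$$\partial_lh_i/h_i=\sum_{g\in S_V}c_g\,\partial_lg/g\qquad\text{for all }l.$$
Apply $\tau$, multiply by $\eta_l$, and sum over $l$. By (5.1) and (5.2),
$$\Big\|\sum_l\eta_l\,\tau(\partial_lh_i)\Big\|\le\|\tau(h_i)\|\le r_i.$$
Taking constant coefficients shows that $\eta$ belongs to
$$P=\{\eta\in\mathcal O_\nu^n:\ |dh_i(\eta)|\le r_i\text{ for all }i\}.$$

The $dh_i$ are obtained from the $dy_i$ by a unitriangular matrix over $\mathcal O(U)$. Hence
$$\mathcal O_\nu^n/P\cong\bigoplus_i\mathcal O_\nu/(\lambda_i,w).$$
The lattice $A_\nu(X)+w\Theta_\nu$ is contained in $P$, because $h_i\in(\lambda_{j+1})$. It has the same colength, because $T_X\to\Theta$ has Smith form $\lambda_1,\dots,\lambda_n$. So it equals $P$ and contains $\eta$. ∎

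## 6. Proof of Theorem A

Let $X\to Y$ be a model and $w$ a monomial on $Y$. Call the model *$w$-smooth* if
$$A_\nu(Y)\subset A_\nu(X)+w\Theta_\nu\qquad\text{for all }\nu.$$
A *$w$-modification* is a model obtained by admissible sequences on $X$ and $Y$, with centres over $V(w)$, along which $T^w_X$ and $T^w_Y$ lift. A composite of $w$-modifications is a $w$-modification. If $\varepsilon\mid w$, then every $\varepsilon$-modification is a $w$-modification.

**Proposition 6.1.** *Suppose that $M^w_Y$ is diagonal and that $T^w_Y$ has corank at most $c$ everywhere, where $0\le c\le n$. Then there is a $w$-modification $X'\to Y'$ which is $w$-smooth.*

*Proof.* We induct on $c$. If $c=0$, then $A_\nu(Y)\subset w\Theta_\nu$, and there is nothing to prove.

Let $c\ge1$. The plan is to principalize a test ideal on the target while preserving enough fields on the source. This will reduce $w$-smoothness to $\varepsilon$-smoothness for a monomial $\varepsilon$ with smaller corank.

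**Step 1: a reference model.** Apply Theorem 3.1 to $X$ and $w$. We obtain a $w$-modification $X_*\to Y$ with $M^w_{X_*}$ diagonal. Let $\lambda_1\mid\dots\mid\lambda_N\mid w$ be its divisors, where $N=\dim X_*$. Fix local diagonal frames, and let $e_1,\dots,e_N$ denote the dual frames of $T_{X_*}$. Let $I$ be the ideal given by Proposition 5.1 for $X_*\to Y$ and $w$.

These data remain fixed. From now on, $X\to Y$ denotes a variable $w$-modification of the reference model.

**Step 2: prepared models.** Call $X\to Y$, together with a monomial $\varepsilon\mid w$ on $Y$, *prepared* if:

- **(a)** $\varepsilon$ is a scale of level $c$ on $Y$, in the sense of Definition 3.3;
- **(b)** each ideal $(\varepsilon,\lambda_i)$ is principal on $X$, and each
$$\xi_i=\frac{\varepsilon}{\gcd(\varepsilon,\lambda_i)}\,e_i$$
is a field on $X$, over the domain of $e_i$.

Put $\ell_i=\lambda_i/\gcd(\varepsilon,\lambda_i)$. Then $\ell_1\mid\dots\mid\ell_N$ and $\varepsilon\ell_i\mid w$, and
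$$\xi_i\in T_X^{\varepsilon\ell_i}\subset T_X^\varepsilon.$$
In particular, (b) persists along any admissible sequence to which $T_X^\varepsilon$ lifts.

A prepared model exists. Take for $\varepsilon$ the $c$-th divisor of the original $M^w_Y$. Condition (a) is then read off from the diagonal form. To obtain (b), principalize the ideals $(\varepsilon,\lambda_i)$ on $X_*$. All fields preserve these ideals, so all fields lift.

Condition (a) has the following consequence. By Lemma 3.2, $M^w_Y$ is diagonal with divisors $\mu_1,\dots,\mu_c,w,\dots,w$, where $\mu_i\mid\varepsilon$ for $i\le c$. Let $\theta_i$ be a diagonal frame and $\eta_i$ the dual frame. Then $(\varepsilon/\mu_i)\eta_i\in T^\varepsilon_Y$ for $i\le c$, and $\eta_i\in T^w_Y$ for $i>c$.

Let $Z\to Y$ be any model, and let $\delta$ be a monomial on $Z$ with $\varepsilon\delta\mid w$. For $\xi\in T_Z^{\varepsilon\delta}$ and $i\le c$, we have $\mu_i\theta_i(\xi)\in(\varepsilon\delta)$. So, as a derivation from $\mathcal O_Y$ to $\mathcal O_Z$,
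$$\xi=\sum_i\theta_i(\xi)\,\eta_i\ \in\ \delta\,\mathcal O_Z\,T^\varepsilon_Y+\mathcal O_Z\,T^w_Y. \tag{6.1}$$

**Step 3: a move on the target.** Take a prepared model, and let $J$ be an ideal on $Y$ such that $I$ is a monomial times $J$. Then $J$ contains a power of $w$ and is preserved by $T^w_Y$. Put
$$J_0=J,\qquad J_{i+1}=J_i+T^\varepsilon_Y(J_i).$$
The module $T^\varepsilon_Y$ is closed under brackets and contains $T^w_Y$. So $T^w_Y$ preserves every $J_i$.

As in §3, take either $C=\mathcal O$ (first kind), or $C=J_{d-1}$ when $J_d=\mathcal O$ and $d\ge1$ (second kind). In both cases $C+T^\varepsilon_Y(C)=\mathcal O$. Since $(w/\varepsilon)T^\varepsilon_Y\subset T^w_Y$ preserves $C$, multiplying this equality by $w/\varepsilon$ gives $w/\varepsilon\in C$.

Perform three operations on $Y$:

1. Principalize $C$, obtaining $C=(\rho)$. Put $\varepsilon'=\varepsilon\rho$, which divides $w$.
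2. Principalize $Q=\sum_{i\ge0}\rho^iJ_i$, obtaining $Q=(q)$.
3. Make $M^{\varepsilon'}$ diagonal by Theorem 3.1.

Call the result $Y'$. All centres lie over $V(w)$. The module
$$\mathfrak h=C\,T^\varepsilon_Y+T^w_Y$$
lifts along $Y'\to Y$. Indeed, it preserves $C$, it preserves $Q$ by (2.1), and its lifts lie in $T^{\varepsilon'}$.

The monomial $\varepsilon'$ is a scale of level $c$ on $Y'$. Condition 1 of Definition 3.3 holds by construction. Condition 2 holds over $V(C)$ by Lemma 2.2, and elsewhere because $T^\varepsilon_Y$ lifts there. Condition 3 follows from (3.2) and $\rho T^\varepsilon_Y\subset T^{\varepsilon'}_{Y'}$.

Put $J'=J/q$, and form $J'_i$ using $T^{\varepsilon'}_{Y'}$. By (2.1) and induction on $i$,
$$\rho^iJ_i/q\subset J'_i.$$
The left sides together generate the unit ideal. After a move of the first kind, we thus have $J'_d=\mathcal O$ for some $d$. In a move of the second kind, $\rho^{d-1}J_{d-1}=(\rho^d)$. So the terms with $i\ge d$ are redundant, and $J'_{d-1}=\mathcal O$.

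**Step 4: the accompanying move on the source.** We extend $Y'\to Y$ to a $w$-modification satisfying (b) for $\varepsilon'$.

By (6.1) with $\delta=w/\varepsilon$, the module $T^w_X$ preserves $C\mathcal O_X$. By (6.1) with $\delta=\ell_i$,
$$\xi_i(C\mathcal O_X)\subset C\mathcal O_X+(\ell_i). \tag{6.2}$$
On $X$, principalize the following ideals in the order shown:
$$C+(\ell_1),\quad C+(\ell_2),\quad\dots,\quad C+(\ell_N),\quad C.$$
Call the result $X_1$, and the resulting monomials $\delta_1,\dots,\delta_N,\rho$. The centres lie over $V(w)$. The module $T^w_X$ preserves all these ideals, so it lifts.

Fix $i$. For $j\le i$ we have $\ell_j\mid\ell_i$, so $\xi_i$ preserves $C+(\ell_j)$ by (6.2). Thus $\xi_i$ lifts through the first $i$ principalizations. At that stage it maps $C$ into $(\delta_i)$. For $h\in C$, the field $(h/\delta_i)\xi_i$ therefore preserves $C$, and hence all the remaining ideals. It lifts to $X_1$.

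It follows that $(\rho/\delta_i)\xi_i$ is a field on $X_1$. This is condition (b) for $\varepsilon'=\varepsilon\rho$, as we now check. Locally on $X$, one of $\varepsilon$ and $\lambda_i$ divides the other.

- If $\lambda_i\mid\varepsilon$, then $\delta_i=1$ and $(\varepsilon',\lambda_i)=(\lambda_i)$.
- If $\varepsilon\mid\lambda_i$, then $\xi_i=e_i$ and $(\varepsilon',\lambda_i)=(\varepsilon\delta_i)$.

In both cases,
$$\frac{\varepsilon'}{\gcd(\varepsilon',\lambda_i)}\,e_i=\frac{\rho}{\delta_i}\,\xi_i.$$

Now pull the sequence $Y'\to Y$ back to $X_1$, obtaining a model $X'\to Y'$. Apply (6.1) with $Z=X_1$ and $\delta=\rho$. Since $C\mathcal O_{X_1}=(\rho)$, every field in $T^{\varepsilon'}_{X_1}$ acts on $k(Y)$ as an $\mathcal O_{X_1}$-linear combination of fields in $\mathfrak h$. Those fields preserve the ideal of every centre of $Y'\to Y$. So $T^{\varepsilon'}_{X_1}$ preserves the pull-back of each successive centre, and lifts to $X'$.

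In particular, $T^w_X$ lifts and (b) persists. Hence $(X'\to Y',\varepsilon')$ is prepared.

**Step 5: conclusion.** Start with $J=I$. After one move of the first kind and finitely many of the second, we reach a prepared model on which $I$ is a monomial.

By (a), $M^\varepsilon_Y$ is diagonal and $T^\varepsilon_Y$ has corank at most $c-1$. The inductive hypothesis gives an $\varepsilon$-modification $X'\to Y'$ which is $\varepsilon$-smooth. On it, $I$ is still a monomial and (b) still holds. We show that it is $w$-smooth.

Fix $\nu$. Suppose that $\sum b_ie_i\in T_{X_*}\otimes\mathcal O_\nu$ maps into $\varepsilon\Theta_\nu$. As $\varepsilon\mid w$, its pairing with $M^w_{X_*}$ lies in $\varepsilon\mathcal O_\nu$. So $\lambda_ib_i\in\varepsilon\mathcal O_\nu$, and $b_ie_i\in\mathcal O_\nu\xi_i$. Thus (b) gives
$$A_\nu(X_*)\cap\varepsilon\Theta_\nu\subset A_\nu(X')\subset A_\nu(X_*). \tag{6.3}$$

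Let $\eta\in A_\nu(Y')$. By Proposition 5.1, there is $a_*\in A_\nu(X_*)$ with $\eta-a_*\in w\Theta_\nu$. By $\varepsilon$-smoothness, there is $a\in A_\nu(X')$ with $\eta-a\in\varepsilon\Theta_\nu$. Then
$$a_*-a\in A_\nu(X_*)\cap\varepsilon\Theta_\nu.$$
By (6.3), $a_*\in A_\nu(X')$. Hence $\eta\in A_\nu(X')+w\Theta_\nu$. ∎

*Proof of Theorem A.* On $Y_0$, the module $M$ is a subbundle off $D$. Make it diagonal by Theorem C, and pull this sequence back to $X_0$. We get a model $X\to Y$, with all centres over $D$.

The cokernel of $T_X\to\Theta$ is supported over $D$. Let $w$ be a power of the ideal of the boundary of $Y$, large enough that $w\Omega_Y\subset M$ and that $w\Theta$ lies in the image of $T_X$. Then $M^w_Y=M$ is diagonal, and $T^w_X$ maps onto $w\Theta$.

Proposition 6.1 with $c=n$ gives a $w$-modification $X'\to Y'$ which is $w$-smooth. Since $T^w_X$ lifts, $w\Theta_\nu\subset A_\nu(X')$ for all $\nu$. Therefore $A_\nu(X')=A_\nu(Y')$ for all $\nu$, and $X'\to Y'$ is log smooth. This proves the first assertion.

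Now let $k$ be algebraically closed, and let $f$ be any dominant morphism of smooth varieties. By generic smoothness, there is a nonzero ideal on the target off whose zero set $f$ is smooth. Principalize it, starting with empty boundaries, and pull the sequence back to the source. The first assertion then gives a log smooth morphism $f'$ with $E'=f'^{-1}(D')$.

We recall why $f'$ is toroidal. At a closed point, let $u=(u_1,\dots,u_s)$ be equations of the components of $E'$. At its image, let $(x,z)$ be coordinates in which the $x_i$ are equations of the components of $D'$. Each $x_i$ is a unit times some $u^{\alpha_i}$. Number them so that $\alpha_1,\dots,\alpha_p$ is a basis of the span of all the $\alpha_i$. After multiplying the $u_j$ by units, étale locally,
$$x_i=u^{\alpha_i}\quad(i\le p),\qquad x_i=u^{\alpha_i}(c_i+v_i)\quad(i>p),$$
where $c_i\in k^\times$ and the $v_i$ vanish at the point. By log smoothness, the $u_j$, the $v_i$ and the pull-backs of the $z_l$ are part of a coordinate system. This is the standard local form of a toroidal morphism. ∎
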